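\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\sing}{\operatorname{Sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Dir}{\operatorname{Dir}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbf G}
\newcommand{\M}{\mathbf M}
\newcommand{\p}{\mathbf p}
\newcommand{\bt}{\mathbf t}
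\newcommand{\bk}{\mathbf k}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\se}{\mathsf e}
\newcommand{\sff}{\mathsf f}
\newcommand{\sg}{\mathsf g}
\newcommand{\sh}{\mathsf h}
\newcommand{\sq}{\mathsf q}
\newcommand{\su}{\mathsf u}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}

\title[Area minimizing currents in rough ambient spaces]{The singular set of area minimizing currents:\\ optimal regularity of the ambient space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q15, 49N60, 49Q05, 35B60}
\keywords{Area minimizing currents, rectifiability, unique continuation}

\begin{document}

\begin{abstract}
We prove that the interior singular set of an $m$-dimensional area minimizing current is countably $(m-2)$-rectifiable in every submanifold of class $C^{1,1}$, and in every Riemannian metric whose first derivatives have modulus of continuity $t\log^{3/2}(1/t)$. Both hypotheses are sharp. Even Almgren's dimension bound fails if $C^{1,1}$ is replaced by $C^{1,\alpha}$ with $\alpha<1$, or if $3/2$ is replaced by a larger exponent.
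\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how smooth the ambient space must be for Almgren's partial regularity theorem to hold, and we prove that the singular set is rectifiable under the same hypothesis. For $\beta>0$ set
\[
\varpi_\beta(t):=t\,\log^\beta\big(e^\beta+t^{-1}\big).
\]

\begin{assumption}\label{a:main}
Let $m\geq2$ and $n\geq1$.
\begin{itemize}
\item[(M)] $\Sigma$ is one of the following:
\begin{itemize}
\item[(M1)] an embedded $(m+n)$-dimensional submanifold of class $C^{1,1}$ of a Euclidean space;
\item[(M2)] an open subset of $\R^{m+n}$ with a $C^1$ Riemannian metric $g$ such that, locally, $|Dg(p)-Dg(p')|\le C\varpi_{3/2}(|p-p'|)$.
\end{itemize}
\item[(C)] $T$ is an $m$-dimensional integral current in $\Sigma$ which is locally area minimizing in $\Sigma$.
\end{itemize}
\end{assumption}

\begin{definition}
A point of $\spt T\setminus\spt\partial T$ is \emph{regular} if $\spt T$ is an embedded $C^1$ submanifold near it. The remaining points of $\spt T\setminus\spt\partial T$ form $\sing(T)$.
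\end{definition}

When $\Sigma$ is smoother this is the usual singular set, by the constancy theorem and elliptic regularity.

Almgren \cite{Alm} proved that $\dim_H\sing(T)\le m-2$ in submanifolds of class $C^5$. De Lellis and Spadaro \cite{DS3,DS4,DS5} gave a new proof, valid in the class $C^{3,\alpha}$. Nardulli and Resende \cite{NR} reached $C^{2,\alpha}$ submanifolds and $C^{2,\alpha}$ metrics, and left open the case of $C^2$ metrics. The rectifiability of $\sing(T)$ was proved in the class $C^{3,\alpha}$ by De Lellis, Minter and Skorobogatova \cite{DSk,DMS}, building on work of Naber and Valtorta \cite{NV}, and independently in Euclidean space by Krummel and Wickramasekera \cite{KW}. Our main result contains all these statements.

\begin{theorem}\label{t:main}
Under Assumption \ref{a:main}, $\sing(T)$ is countably $(m-2)$-rectifiable. In particular, $\dim_H\sing(T)\le m-2$.
\end{theorem}

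Here rectifiable means covered, up to an $\cH^{m-2}$-null set, by countably many Lipschitz images of $\R^{m-2}$. Neither (M1) nor (M2) can be weakened on its scale.

\begin{theorem}\label{t:sharp}
Let $m\geq2$. Assume either that $\beta>3/2$ and $n\geq4$, or that $\beta>2$ and $n\geq1$. Then there are a $C^1$ metric $g$ on a ball of $\R^{m+n}$ with $|Dg(p)-Dg(p')|\le C\varpi_\beta(|p-p'|)$, and an $m$-dimensional area minimizing current whose singular set is an $(m-1)$-dimensional disk. For every $\alpha<1$ such a current also exists in a $C^{1,\alpha}$ submanifold of a Euclidean space.
\end{theorem}

We do not decide the range $3/2<\beta\le2$ in codimension $n\le3$, nor whether $\cH^{m-2}\res\sing(T)$ is locally finite. For smoother $\Sigma$, the papers \cite{DMS,KW,CS} contain further information that we do not recover, such as the a.e.\ uniqueness of tangent cones.

The proof of Theorem \ref{t:main} uses the theory of multiple valued functions and their graphs \cite{DS1,DS2}, but none of the estimates of \cite{DS3,DS4,DS5,DSk,DMS,KW}. It has four steps.

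\subsection{Superlinear approximation}
In Section \ref{s:approx} we prove Almgren's strong approximation estimate in any $C^1$ metric. As in \cite{DS3}, we start from the BV estimate for slices of Jerrard and Soner \cite{JS}. We then truncate with the maximal function of the tilt rather than of the excess. This is the method of Lewis \cite{Lew} for elliptic systems, and it reduces the estimate to hole filling.

\subsection{Planar frequency and slow points}
Following Krummel and Wickramasekera \cite{KW}, we use a frequency function relative to planes to separate the points at which $T$ flattens almost quadratically (\emph{fast points}) from the others (\emph{slow points}). Their monotonicity formula assumes a power decay of the excess. In Section \ref{s:planar} we prove one which holds at every point, and deduce that the slow points form a rectifiable set. The addition of a power of the radius to a frequency function is borrowed from \cite{CSS,FRS}. The passage from monotonicity to rectifiability goes back to \cite{NV,DMSV}, and we use it in the form made possible by \cite{AT,DF}.

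\subsection{A center manifold below $C^3$}
The fast points lie on countably many center manifolds, as in \cite{DSk,KW}. We build them in Section \ref{s:cm}, with stopping conditions modelled on \cite{DS4}. They only need two derivatives, a fact exploited for two-valued graphs in \cite{SW}. This allows us to average over a single plane.

\subsection{Unique continuation and fast points}
In Section \ref{s:carleman} a Carleman estimate shows that a singular fast point has finite order of contact with the center manifold. This is where the exponent $3/2$ appears. That Carleman estimates for multiple valued maps follow from inner and outer variations was observed by Halavati and Spolaor \cite{HS}. We conclude in Section \ref{s:fast} with a frequency function similar to that of \cite{DS5}. Theorem \ref{t:sharp} is proved in Section \ref{s:examples}, by calibrating a surface inspired by Meshkov's example \cite{Mes}.

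\section{Preliminaries}\label{s:prelim}

By Lemma \ref{l:harmonic}, (M1) is locally a special case of (M2). We therefore assume (M2) and write $\varpi:=\varpi_{3/2}$. Since $\varpi(t)$ increases and $\varpi(t)/t$ decreases,
\begin{equation}\label{e:mod}
\varpi(t)\le C\log^{3/2}(1/s)\,(t+s)\qquad\text{for } t\geq0,\ 0<s\le\tfrac12 .
\end{equation}
The theorem is local. So we may assume that $g$ is uniformly close to $\Id$, that $\partial T=0$ in $\Sigma$, and that $\M_g(T)\le\M_g(T+R)$ for all compactly supported integral cycles $R$. Restrictions of $T$ to Borel sets inherit this inequality. All competitors below stay within a distance comparable to the scale under consideration, which is as small as we wish. Hence we ignore $\partial\Sigma$, and bounds on rescaled metrics are only meant on the bounded regions involved.

\subsection{Notation and known facts}
We write $p=(x,y)\in\R^m\times\R^n$, $\p(p)=x$ and $\vec e=e_1\wedge\dots\wedge e_m$. Balls of $\R^{m+n}$ are denoted by $\bB_r$, balls of $\R^m$ by $B_r$, and $\bC_r(x)=B_r(x)\times\R^n$. The symbols $\M$, $\|T\|$, $\vec T$ refer to the Euclidean metric. The orthogonal projections onto a plane $\pi$ and onto the tangent plane of $T$ are $P_\pi$ and $P_T$, and $v^\perp=v-P_Tv$.

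Stationarity with respect to $g$ gives
\begin{equation}\label{e:stat}
\Big|\int\dv_TX\,d\|T\|\Big|\le C\int\big(|g-\Id||DX|+|Dg||X|\big)\,d\|T\|\qquad\forall X\in C^1_c .
\end{equation}
The following facts are standard consequences of \eqref{e:stat} and of minimality, cf.\ \cite[\S17, \S34, \S35]{Sim}. The density $\Theta$ exists and $C^{-1}r^m\le\|T\|(\bB_r(p))\le Cr^m$, locally uniformly for $p\in\spt T$. If $g(p)=\Id$, the rescalings of $T$ at $p$ subconverge to area minimizing cones, as currents, as varifolds and in the sense of supports. If such a cone satisfies $v^\perp=0$ for all $v$ in an $(m-1)$-dimensional subspace, it is a plane with integer multiplicity. Since $\Theta$ is locally bounded, only finitely many multiplicities $Q$ occur, and constants may depend on them.

For a $Q$-valued map $N=\sum_l\cur{N_l}$ we set $\bar N=\frac1Q\sum_lN_l$ and $\mathring N=\sum_l\cur{N_l-\bar N}$. Expressions such as $|DN\,v-cN|^2$ are summed over the sheets, and $\bG_N$ is the graph current of \cite{DS2}. From \cite{DS1} we use the Lipschitz extension theorem, Almgren's embedding $\boldsymbol\xi$ and retraction $\boldsymbol\rho$, the basic theory of $W^{1,2}$ maps, and the following result (\cite[Theorem 0.9 and Proposition 3.22]{DS1}).

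\begin{theorem}\label{t:dir}
Let $u$ be locally $\Dir$-minimizing in a ball, with $\bar u\equiv0$ and $|u|\not\equiv0$. Then $u$ is continuous and $\dim_H\{|u|=0\}\le m-2$.
\end{theorem}

\subsection{Splitting the area}

\begin{assumption}\label{a:cyl}
In the cylinder $\bC_R(x_0)$, $g$ is a $C^1$ metric with $\|g-\Id\|_{C^1}\le\frac12$ and $|Dg(x,y)-Dg(x,0)|\le\varpi(|y|)$. The integer rectifiable current $S$ is $g$-minimizing, has finite mass, bounded support and no boundary in $\bC_R(x_0)$, and $\p_\sharp S=Q\cur{B_R(x_0)}$ with $Q\geq1$.
\end{assumption}

Set $\bt:=|\vec S-\vec e\,|$. Then
\begin{equation}\label{e:excess}
\p_\sharp\|S\|=Q\cL^m+\tfrac12\p_\sharp(\bt^2\|S\|).
\end{equation}
Consider the $C^1$ form $\omega(\xi):=\langle\vec e,\xi\rangle_g/|\vec e\,|_g$. For Euclidean unit $m$-vectors $\xi$,
\begin{equation}\label{e:coercive}
C^{-1}|\xi-\vec e\,|^2\le|\xi|_g-\omega(\xi)\le C|\xi-\vec e\,|^2 .
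\end{equation}
For a matrix $P$ with columns $P_j\in\R^n$ let $\xi(P)=\bigwedge_j(e_j+P_j)$ and $G(p,P)=|\xi(P)|_g-\omega(\xi(P))$. Let $(a^{jk}(x))$ be the inverse of the restriction of $g(x,0)$ to $\R^m$. For $v\in\R^n$ let $|v|_b^2$ be $|\vec e\,|_g$ times the squared $g(x,0)$-distance of $v$ from $\R^m$. Then $a$ and $b$ are $C^1$ and uniformly positive. For bounded $P$, Taylor's formula gives
\begin{equation}\label{e:taylor}
\begin{gathered}
G=\tfrac12a^{jk}\langle P_j,P_k\rangle_b+O\big((|y|+|P|)|P|^2\big),\qquad|D_pG|\le C|P|^2,\\
D_PG:P'=a^{jk}\langle P_j,P'_k\rangle_b+O\big((|y|+|P|)|P||P'|\big).
\end{gathered}
\end{equation}
Define $\bk(x)\in\R^n$ by $\bk(x)\cdot v=d\omega(x,0)(v\wedge\vec e\,)$. Up to normalization, this is the mean curvature of $\{y=0\}$.

Let $N$ be a $Q$-valued map with $\Lip(N)\le1$. Then $\M_g(\bG_N)=\int\sum_lG((x,N_l),DN_l)+\bG_N(\omega)$. Let $X=(Y(x),V(x,y))$ be $C^1$ and compactly supported in $x$. The variation of $\bG_N(\omega)$ along $X$ is $\bG_N(\iota_Xd\omega)$, and $X\wedge\xi(P)=(V-PY)\wedge\xi(P)$. Hence the first variation of $\M_g(\bG_N)$ equals
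\begin{equation}\label{e:var}
\int\sum_l\Big[G\dv Y+D_pG\cdot X+D_PG:\big(D(V(x,N_l))-DN_l\,DY\big)+\bk_l\cdot\big(V(x,N_l)-DN_l\,Y\big)\Big],
\end{equation}
where $|\bk_l|\le C\|Dg\|_\infty$ and $|\bk_l-\bk|\le C(\varpi(|N_l|)+|DN_l|)$. If $\bG_N=S$ outside $U\times\R^n$, then by the stationarity of $S$ the modulus of \eqref{e:var} is at most
\begin{equation}\label{e:varerr}
C\int_{U\times\R^n}(|X|+|DX|)\,d(\|S\|+\|\bG_N\|).
\end{equation}

\subsection{A rectifiability criterion}
For $d\geq m$ let $\mathscr B$ be the family of balls $B\subset\R^d$ with radius $\varrho_B\in\{2^{-j}:j\geq0\}$ and center in $\frac{\varrho_B}{8d}\mathbb Z^d$. Let $\mathscr B(z)=\{B\in\mathscr B:z\in\frac12B\}$. This family contains boundedly many balls of each radius.

\begin{lemma}\label{l:criterion}
For each $B\in\mathscr B$ let $\cP_B\geq0$ be a polynomial of degree at most $2$ on $\R^d$, and let $\lambda_B$ be the $(m-1)$-th smallest eigenvalue of its quadratic part. Consider the points $z$ such that, after discarding finitely many balls, $\lambda_B>0$ for $B\in\mathscr B(z)$ and
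\[
\sum_{B\in\mathscr B(z)}\frac{\cP_B(z)}{\varrho_B^2\lambda_B}<\infty .
\]
These points form a countably $(m-2)$-rectifiable set.
\end{lemma}

\begin{proof}
Let $V_B$ be the affine plane through a minimum point of $\cP_B$ spanned by eigenvectors of the $m-2$ smallest eigenvalues. Then $\cP_B\geq\lambda_B\dist^2(\cdot,V_B)$. So it suffices to consider the Borel set $A$ on which $\sum_{\mathscr B(z)}\varrho_B^{-2}\dist^2(z,V_B)\le M$, for a fixed $M$. Note that, for dyadic $\varrho$, every ball of radius $\varrho/4$ lies in $\frac12B$ for some $B$ with $\varrho_B=\varrho$.

If $m=2$, the points $z$ with $\dist(z,V_B)\le\varrho_B/20$ for all $B\in\mathscr B(z)$ of radius at most $2^{-j}$ form a discrete set. Hence $A$ is countable.

If $m\geq3$, by \cite[Theorem 1.1]{DF} a Borel set is $(m-2)$-rectifiable as soon as all its closed subsets $F$ with $\cH^{m-2}(F)<\infty$ are. By the upper density bound we may decompose $F$ and assume that $\mu=\cH^{m-2}\res F$ satisfies $\mu(B_r(z))\le Cr^{m-2}$. Put $\beta(z,r)^2=\inf_Vr^{-m}\int_{B_r(z)}\dist^2(\cdot,V)\,d\mu$, where $V$ ranges over affine $(m-2)$-planes. Then
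\[
\int\!\!\int_0^{1/4}\beta(z,r)^2\,\frac{dr}r\,d\mu(z)\le C\sum_B\frac{\mu(B)}{\varrho_B^{m}}\int_{\frac12B}\dist^2(\cdot,V_B)\,d\mu\le CM\mu(F).
\]
The inner integral is thus finite $\mu$-a.e., and by \cite{AT} this implies that $F$ is rectifiable.
\end{proof}

\section{Lipschitz approximation and harmonic limits}\label{s:approx}

\subsection{Truncation}
Under Assumption \ref{a:cyl} let $\nu=\p_\sharp(\bt\|S\|)$, extended by zero outside $B_R(x_0)$.

\begin{lemma}\label{l:trunc}
There is $\lambda_0\in\,]0,1[$ with the following property. For $0<\lambda\le\lambda_0$ let
\[
K=\{x\in B_R(x_0):\nu(B_s(x))\le\lambda|B_s|\ \ \forall s>0\},\qquad U=B_R(x_0)\setminus K .
\]
Then there is a $Q$-valued map $N$ with $\Lip(N)\le\lambda/\lambda_0$ and $\bG_N=S$ on $K\times\R^n$. Moreover,
\begin{equation}\label{e:weak}
|U|\le\frac C\lambda\int_{\{\bt>\lambda/4Q\}}\bt\,d\|S\| .
\end{equation}
\end{lemma}

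\begin{proof}
By \eqref{e:excess} and $\bt\le2$, $\p_\sharp\|S\|\le Q\cL^m+\nu$. On $K$ this measure is therefore at most $(Q+\lambda)\cL^m$. So for a.e.\ $x\in K$ the slice $S_x=\langle S,\p,x\rangle$ is a sum of $Q$ positive Dirac masses.

Let $\psi\in C^1(\R^n)$ with $|D\psi|\le1$, and let $Y\in C^1_c(B_R(x_0),\R^m)$. Then $\int S_x(\psi)\dv Y=-S(d\psi\wedge\iota_Ydx)$, and the last form vanishes on $\vec e$. Thus $x\mapsto S_x(\psi)$ is a BV function whose derivative is bounded by $C\nu$. By the maximal function estimate, it is $C\lambda$-Lipschitz on its Lebesgue points in $K$. Kantorovich duality, applied to a countable dense set of $\psi$, shows that $x\mapsto S_x$ is $C\lambda$-Lipschitz on almost all of $K$. Let $N$ be a Lipschitz extension of this map, with $N=Q\cur0$ if $|K|=0$.

Over $K$, the rectifiable current $S-\bG_N$ has vanishing slices, so by the area formula it is carried by a set with Lebesgue-null projection. Its mass also projects to an absolutely continuous measure. Hence it vanishes.

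Finally, let $\nu'=\p_\sharp(\bt\|S\|\res\{\bt>\lambda/4Q\})$. Then $\nu\le\frac\lambda{4Q}(Q\cL^m+\nu)+\nu'$, so $\nu\le\frac\lambda2\cL^m+2\nu'$. Now \eqref{e:weak} is the weak type estimate for the maximal function of $\nu'$.
\end{proof}

For $\lambda=\lambda_0$ we call $N$ \emph{the Lipschitz approximation} of $S$, and we set
\[
\fb:=\p_\sharp(\|S\|+\|\bG_N\|)\res U+|DN|^3\cL^m .
\]
Over $K$, $|DN_l|$ is comparable to $\bt$. So \eqref{e:excess}, the inequality $\bt^2\le1+\bt^3$ and \eqref{e:weak} give, for Borel sets $A$,
\begin{equation}\label{e:bad}
\fb(A)\le C|A\cap U|+C\int_{A\times\R^n}\bt^3\,d\|S\|,\qquad|U|\le C\int\bt^3\,d\|S\| .
\end{equation}

\subsection{The superlinear estimate}

\begin{proposition}\label{p:super}
There is $\delta\in\,]0,\frac18]$ such that, under Assumption \ref{a:cyl} with $R\le4$,
\[
R^{-m}\int_{\bC_{R/2}(x_0)}\bt^3\,d\|S\|\le C\Big(R^{-m}\int_{\bC_R(x_0)}\bt^2\,d\|S\|\Big)^{1+8\delta}.
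\]
\end{proposition}

The exponent $\delta$ is fixed from now on.

\begin{proof}
Rescale to $x_0=0$ and $R=2$. We may assume that $E=\int\bt^2d\|S\|$ is positive and small. Set $\theta=E^{1/(20m)}$ and
\[
f(\lambda,r)=\int_{\bC_r\cap\{\bt>\lambda\}}\bt^2\,d\|S\| .
\]
Fix $\lambda\in[\theta^2,\theta]$ and $r\in[1+\theta,2]$, and apply Lemma \ref{l:trunc} in $\bC_r$ with parameter $4Q\lambda$. By \eqref{e:weak} and \eqref{e:excess}, $S-\bG_N$ has mass at most $CE\theta^{-4}$ in $\bC_r$. For some $s\in\,]r-\theta,r[$, the boundary of $(\bG_N-S)\res\bC_s$ has mass at most $CE\theta^{-5}$. By the isoperimetric inequality there is a current $Z$ such that $R_0=(\bG_N-S)\res\bC_s+Z$ is a cycle and
\[
\M(Z)\le C(E\theta^{-5})^{\frac m{m-1}}\le CE^{1+\frac1{2m}} .
\]
Filling $R_0$ in turn and using $|d\omega|\le C$, we get $|R_0(\omega)|\le C\M(R_0)^{\frac{m+1}m}\le CE^{1+\frac1{2m}}$.

We now use $\M_g(S)\le\M_g(S+R_0)$. We cancel the common part over $K$, subtract the action of $\omega$ and apply \eqref{e:coercive}. This gives
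\[
\int_{(U\cap B_s)\times\R^n}\bt^2\,d\|S\|\le C\lambda^2|U|+CE^{1+\frac1{2m}}\le C_1\lambda\int_{\bC_r\cap\{\bt>\lambda\}}\bt\,d\|S\|+CE^{1+\frac1{2m}} .
\]
Choose a constant $L\geq2+2C_1$ such that $\bt\le L\lambda$ over $K$. Splitting the last integral at the level $L\lambda$, we find
\[
f(L\lambda,r-\theta)\le C_1\big(f(\lambda,r)-f(L\lambda,r)\big)+\tfrac12f(\lambda,r)+CE^{1+\frac1{2m}} .
\]
Adding the inequality $C_1f(L\lambda,r-\theta)\le C_1f(L\lambda,r)$ yields
\[
f(L\lambda,r-\theta)\le\frac{C_1+\frac12}{C_1+1}\,f(\lambda,r)+CE^{1+\frac1{2m}} .
\]
We iterate $\lfloor\log_L(1/\theta)\rfloor$ times, starting from $(\theta^2,2)$. The total loss of radius is less than $1$, and we obtain $f(\theta,1)\le CE^{1+c}$ for some $c>0$. Finally, $\int_{\bC_1}\bt^3d\|S\|\le\theta E+2f(\theta,1)$.
\end{proof}

\subsection{Harmonic limits}
The next lemma provides the lower bounds for $\lambda_B$ needed in Lemma \ref{l:criterion}.

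\begin{lemma}\label{l:wall}
Let $S_k,g_k$ satisfy Assumption \ref{a:cyl} in a fixed cylinder $\bC_R$. Let $\eps_k,h_k\to0$ be positive numbers such that
\[
|Dg_k|\le\eps_k,\qquad|Dg_k(x,y)-Dg_k(x,0)|\le\eps_k(|y|+h_k).
\]
Let $N_k$ be $1$-Lipschitz $Q$-valued maps on $B_R$ such that, for some $\alpha>0$,
\begin{gather*}
\int\big(|N_k|^2+|DN_k|^2\big)\le Ch_k^2,\qquad\int|\mathring N_k|^2\geq C^{-1}h_k^2,\\
\M(S_k-\bG_{N_k})+\int|DN_k|^3+\int|D\mathring N_k\,x-\alpha\mathring N_k|^2=o(h_k^2).
\end{gather*}
Let $0<t<R$, and let $K_k\subset B_t$ satisfy $|B_t\setminus K_k|=o(h_k^2)$. Then there is no $(m-1)$-dimensional subspace $V\subset\R^m$ such that each $v\in V$ is a limit of vectors $v_k$ with
\[
\min_{c\in\R}\int_{K_k}|D\mathring N_k\,v_k-c\mathring N_k|^2=o(h_k^2).
\]
\end{lemma}

By \eqref{e:mod}, the hypotheses on $g_k$ hold when $g_k$ is the rescaling of a metric as in Assumption \ref{a:cyl} at a scale $r_k\to0$, provided $h_k$ is at least a fixed power of $r_k$.

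\begin{proof}
Along a subsequence, $u_k=\mathring N_k/h_k$ converges in $L^2$ to some $u\in W^{1,2}$ with $\bar u=0$ and $|u|\not\equiv0$, and the coefficients $a,b$ converge to constants. Let $\Dir$ denote the Dirichlet energy with these constant coefficients. It is the usual one up to linear changes of variables. Note that $\sup|N_k|\to0$.

We claim that $u$ is locally $\Dir$-minimizing. Otherwise there are $s<R$, $\theta>0$ and a map $w$, equal to $u$ outside $B_s$, with $\Dir(w)\le\Dir(u)-2\theta$. Given $\eta>0$, choose an annulus $A=B_{s_2}\setminus B_{s_1}$, with $s<s_1<s_2<R$, on which $u$ and infinitely many $u_k$ have energy at most $\eta$. By Lipschitz truncation there is a Lipschitz map $w'$ on $B_{s_2}$ whose squared $L^2$ distance from $w$ is at most $\eta(s_2-s_1)^2$, and whose energies on $B_{s_1}$ and on $A$ exceed those of $w$ by at most $\eta$. With a cutoff $\chi$ going from $1$ to $0$ across $A$, set
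\[
w_k=\boldsymbol\xi^{-1}\circ\boldsymbol\rho\big(\chi\,\boldsymbol\xi(w')+(1-\chi)\,\boldsymbol\xi(u_k)\big).
\]
For large $k$ the energy of $w_k$ on $A$ is at most $C\eta$. If $\eta$ is small, lower semicontinuity gives $\Dir(w_k)\le\Dir(u_k)-\theta$.

Let $N_k'$ be the map with average $\bar N_k$ and average-free part $h_k\mathring w_k$. It agrees with $N_k$ outside $B_{s_2}$, and
\[
\Dir(N_k')\le\Dir(N_k)-\theta h_k^2,\qquad|N'_k|+|DN_k'|\le C\big(|DN_k|+|N_k|+h_k\big).
\]
By the homotopy formula, $\bG_{N'_k}(\omega)-\bG_{N_k}(\omega)$ is the difference of the values at $N=N_k'$ and at $N=N_k$ of
\[
\int\sum_l\int_0^1d\omega(x,\tau N_l)\big(N_l\wedge\xi(\tau DN_l)\big)\,d\tau\,dx=Q\int\bk\cdot\bar N+o(h_k^2).
\]
The two averages agree, so this difference is $o(h_k^2)$. By \eqref{e:taylor}, $\M_g(\bG_{N_k'})\le\M_g(\bG_{N_k})-\frac\theta2h_k^2+o(h_k^2)$. Then $S_k+\bG_{N_k'}-\bG_{N_k}$ has less mass than $S_k$. This proves the claim.

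Passing to the limit in the distributional derivatives of $|u_k|^2$, we get $x\cdot\nabla|u|^2=2\alpha|u|^2$. Since $u$ is continuous, $|u|(0)=0$. Suppose that $V$ exists and let $v\in V$. By Theorem \ref{t:dir}, $|u|\not\equiv0$ on $B_t$. Hence $\int_{K_k}|\mathring N_k|^2\geq C^{-1}h_k^2$ and the optimal constants $c$ are bounded. The set $B_t\setminus K_k$ then contributes $o(h_k^2)$, and in the limit $\partial_v|u|^2=2c|u|^2$ in $B_t$ for some $c$. Therefore $|u|$ vanishes on $V\cap B_t$, which contradicts Theorem \ref{t:dir}.
\end{proof}

\section{Planar frequency and slow points}\label{s:planar}

Fix $z\in\spt T$. Constants in this section may depend on $z$. After an affine and then a quadratic change of coordinates, $z=0$, $g(0)=\Id$ and $Dg(0)=0$. Let $T_r$ be the image of $T$ under $p\mapsto p/r$. By \eqref{e:stat},
\begin{equation}\label{e:stat2}
\Big|\int\dv_TX\,d\|T_r\|\Big|\le Cr^{2-\delta/4}\|X\|_{C^1}\qquad\forall X\in C^1_c(\bB_8).
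\end{equation}
Let $\phi_0(p)=(1-|p|^2)_+^4$ and define $\phi_1,\phi_2$ by $\nabla\phi_j=-\phi_{j+1}\,p$. Let $\pi_r$ minimize $\int\phi_1|P_\pi^\perp p|^2d\|T_r\|$ among $m$-dimensional subspaces $\pi$, and write $y=P_{\pi_r}^\perp p$.

\begin{definition}[Planar frequency]
Let $\kappa=1-\delta/4$. Integrating with respect to $\|T_r\|$, set
\begin{align*}
H(r)&=\int\phi_1|y|^2+r^{2\kappa},&
F(r)&=-\int\phi_1\,y\cdot p^\perp+\kappa r^{2\kappa},\\
W(r)&=\int\phi_1|p^\perp|^2+\kappa^2r^{2\kappa},&
D(r)&=2\int\phi_0-2\Theta(z)\int_{\R^m}\phi_0\,dx+\kappa r^{2\kappa},
\end{align*}
and $I=D/H$, $q=W/H-F^2/H^2$.
\end{definition}

Expanding the square, we see that
\begin{equation}\label{e:q}
qH=\int\phi_1\Big|p^\perp+\frac FH\,y\Big|^2+\Big(\kappa-\frac FH\Big)^2r^{2\kappa}\geq0 .
\end{equation}
The function $H$ is bounded and locally Lipschitz, and $r^{m+2}H(r)$ is nondecreasing.

\subsection{First variations}

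\begin{lemma}\label{l:flat}
For small $r$, with $\eta=H(8r)$, we have
\begin{equation}\label{e:cacc}
\int_{\bB_6}\big(|y|^2+|P_T-P_{\pi_r}|^2\big)\,d\|T_r\|\le C\eta .
\end{equation}
If $\eta$ is also small, then $Q=\Theta(z)$ is an integer and $|y|\le C\eta^{1/(m+2)}$ on $\spt T_r\cap\bB_6$. Moreover, taking the suitably oriented $\pi_r$ as the horizontal plane, $S=T_r\res(\bB_6\cap\bC_4)$ satisfies Assumption \ref{a:cyl} and $\int_{\bC_3}\bt^2d\|S\|\le C\eta$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. A tangent cone contained in a plane is an integer multiple of that plane. So, by compactness, $\Theta(z)=Q$ is an integer and $T_r$ is as close as we wish to $Q\cur{\pi_{8r}}$ in $\bB_7$.

For $A=P_{\pi_r}^\perp P_{\pi_{8r}}$ we get $|A|^2\le C\int_{\bB_{1/2}}|Ap|^2\le C(H(r)+\eta)\le C\eta$. Hence $\int_{\bB_7}|y|^2\le C\eta$. Testing \eqref{e:stat2} with $\zeta^2y$, for a cutoff $\zeta$, gives \eqref{e:cacc}. The height bound follows from the lower bound on the mass of balls. By the closeness to the plane, $S$ satisfies Assumption \ref{a:cyl} and $\int\bt^2d\|S\|$ is small.

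Choose $Y\in C_c^\infty(B_4,\R^m)$ with $\dv Y\geq0$ outside $B_1$ and $\dv Y\geq1$ on $B_3\setminus B_1$. Since $\dv_TY=\dv Y+O(|P_T-P_{\pi_r}|^2)$, \eqref{e:stat2} and \eqref{e:excess} give $\int\bt^2\dv Y\,d\|S\|\le C\eta$. Moreover
\begin{equation}\label{e:tilts}
\bt^2=\tfrac12|P_T-P_{\pi_r}|^2+O(\bt^3).
\end{equation}
Using Proposition \ref{p:super} we conclude that
\[
\int_{\bC_3}\bt^2\le C\eta+C\int_{\bC_1}\bt^2\le C\eta+C\Big(\int_{\bC_2}\bt^2\Big)^{1+8\delta},
\]
and the last term can be absorbed.
\end{proof}

\begin{lemma}\label{l:ode}
There is $\eps\in\,]0,\frac14]$ such that, for a.e.\ small $r$,
\begin{equation}\label{e:ode}
|rD'-2W|+|rH'-2F|+|D-F|\le CH(8r)^{1+4\eps}.
\end{equation}
Moreover $rD'\geq W$ and $D>0$, and $D$, $F$, $rH'$ tend to $0$ as $r\downarrow0$.
\end{lemma}

\begin{proof}
Testing \eqref{e:stat2} with $f(p)\,p$ shows that $r\frac d{dr}\int f\,d\|T_r\|=-\int p^\perp\cdot\nabla f\,d\|T_r\|+O(r^{2-\delta/4})$. Where $H$ is differentiable, its derivative can be computed with $\pi_r$ held fixed. Thus
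\[
rD'=2W+O(r^{2-\delta/4}),\qquad rH'=2F+\int\phi_2|y|^2|p^\perp|^2+O(r^{2-\delta/4}).
\]
Since $2\kappa<2-\delta/4$, we get $rD'\geq W$. Clearly $D(0^+)=0$, and $\int_{\bB_1}|p^\perp|^2d\|T_r\|\to0$ because the limits of $T_r$ are cones. This proves the last sentence of the lemma.

For \eqref{e:ode} we may assume that $\eta=H(8r)$ is small, and we use Lemma \ref{l:flat}. Testing \eqref{e:stat2} with $\phi_0y$ gives
\[
F-\kappa r^{2\kappa}=\int\Big(\tfrac12\phi_0|P_T-P_{\pi_r}|^2-\phi_1|y|^2\Big)+O(r^{2-\delta/4}).
\]
On the other hand, by \eqref{e:excess},
\[
D-\kappa r^{2\kappa}=\int\Big(\phi_0(x,0)\,\bt^2+2\phi_0(x,y)-2\phi_0(x,0)\Big)\,d\|S\| .
\]
We now use \eqref{e:tilts}, Taylor's formula for $\phi_0$ and the bound $|p^\perp|\le C(|y|+\bt)$. The left side of \eqref{e:ode} is then at most
\[
Cr^{2-\delta/4}+C\int_{\bC_1}\big(|y|^4+|y|^2\bt^2+\bt^3\big)\,d\|S\| .
\]
Each term is bounded by a power of $\eta$ larger than one, by $r^{2\kappa}\le\eta$, Lemma \ref{l:flat} and Proposition \ref{p:super}.
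\end{proof}

\subsection{Monotonicity}
The function $H^{4\eps}$ need not be integrable with respect to $dr/r$. The point of the next proof is that this error matters only when $I>D^\eps$, and is then dominated by a derivative.

\begin{theorem}\label{t:planar}
There is $\alpha=\alpha(z)\in[0,\kappa]$ such that $I$, $F/H$ and $rH'/(2H)$ tend to $\alpha$ as $r\downarrow0$. Moreover $\int_0^{r_0}(q+W)\frac{dr}r<\infty$ for some $r_0>0$.
\end{theorem}

\begin{proof}
Fix $K>1$. Consider first an interval of radii, small in terms of $K$, on which
\begin{equation}\label{e:doubling}
H(8r)\le KH(r).
\end{equation}
By Lemma \ref{l:ode}, on this interval
\begin{gather}
\Big|\frac{rH'}{2H}-I\Big|+\Big|\frac FH-I\Big|\le\min\Big\{CH^{4\eps},\frac{o(1)}H\Big\}=o(1),\label{e:logH}\\
rI'=2q+2\frac FH\Big(\frac FH-I\Big)+O\big((1+I)H^{4\eps}\big)=2q+O\big((1+I)H^{4\eps}\big).\label{e:I'}
\end{gather}
We claim that $J:=\max\{I,D^\eps\}+D^\eps$ satisfies
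\begin{equation}\label{e:J}
rJ'\geq\eps q\qquad\text{a.e.}
\end{equation}
Recall that $r(D^\eps)'\geq\eps D^{\eps-1}W$. Where $I\le D^\eps$, we have $q\le W/H=IW/D\le D^{\eps-1}W$, and \eqref{e:J} follows.

Where $I>D^\eps$, we have $H<D^{1-\eps}$, so $H^{4\eps}\le D^{3\eps}$. By \eqref{e:logH}, $F/H\geq I/2$. Hence $W\geq F^2/H\geq DI/4$ and $r(D^\eps)'\geq\frac\eps4D^\eps I$. The error in \eqref{e:I'} is at most $CD^{2\eps}I$, which is smaller. Thus $r(I+D^\eps)'\geq2q$, and \eqref{e:J} is proved.

It remains to establish \eqref{e:doubling}. Since $H\geq r^2$, there are arbitrarily small $r_1$ with $H(64r_1)\le64^3H(r_1)$. As $r^{m+2}H$ is monotone, \eqref{e:doubling} holds on $[r_1,8r_1]$ with $K_0=64^{m+5}$. By \eqref{e:cacc} and \eqref{e:ode}, $D(r)\le CH(8r)$. So $J(8r_1)\le J_0$, with $J_0$ independent of $r_1$.

Take $K=K_0+8^{2J_0+1}$ and then $r_1$ small. Let $]r_2,8r_1]$ be the largest interval on which \eqref{e:doubling} holds, so that $r_2\le r_1$. On it $I\le J\le J_0$, and thus $rH'/H\le2J_0+1$. If $r_2>0$, this gives $H(8r_2)<KH(r_2)$, contradicting maximality. Hence $r_2=0$.

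Therefore $J$ has a limit $\alpha\geq0$ and $\int q\,dr/r<\infty$. Since $D\to0$, also $I\to\alpha$, and \eqref{e:logH} gives the other two limits. The bound $\alpha\le\kappa$ follows from $H\geq r^{2\kappa}$, and $\int W\,dr/r<\infty$ follows from $rD'\geq W$.
\end{proof}

\begin{definition}
The point $z$ is \emph{slow} if $\alpha(z)<\kappa$, and \emph{fast} if $\alpha(z)=\kappa$.
\end{definition}

\subsection{Rectifiability of the slow points}

\begin{proposition}\label{p:slow}
The set of slow points is countably $(m-2)$-rectifiable.
\end{proposition}

\begin{proof}
We apply Lemma \ref{l:criterion} in the original coordinates of $\R^{m+n}$. For $B\in\mathscr B$, take norms and projections with respect to the value $g_B$ of $g$ at the center of $B$. Let the plane $\pi_B$ realize $E_B=\min_\pi\varrho_B^{-m}\int_B|P_T-P_\pi|^2d\|T\|$. Set
\[
\cP_B(z)=\frac1{\varrho_B^{m}}\int_B|(p-z)^\perp|^2d\|T\|+\frac1{\varrho_B^{m}E_B}\min_{c,\Lambda}\int_B\big|(p-z)^\perp-cp-\Lambda(P_{\pi_B}p)\big|^2d\|T\|,
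\]
where $c\in\R$ and $\Lambda:\pi_B\to\R^{m+n}$ is affine. If $E_B=0$ or $B\not\subset\Sigma$, set $\cP_B=0$. Each term is the squared norm of an affine function of $z$ with values in a Hilbert space, so $\cP_B$ is a nonnegative polynomial of degree at most $2$.

\smallskip
\emph{Step 1: upper bound.} Fix a slow point $z$. For each small dyadic $\varrho$ choose $r\in[32\varrho,64\varrho]$ in such a way that $\sum_\varrho(q(r)+W(r))<\infty$. Put $h^2=H(r)$, so that $r^2\le r^{\delta/2}h^2$. Let $B\in\mathscr B(z)$ have radius $\varrho$. We make the affine change of coordinates which gives $z=0$ and $g(0)=\Id$, and we rescale by $\varrho$. Then $\bB_{1/4}\subset B\subset\bB_2$.

At this scale the quadratic change of coordinates moves points and tangent planes by $O(r)$. Replacing $\Id$ with $g_B$ changes projections by $O(r)$. Hence \eqref{e:q}, \eqref{e:cacc} and \eqref{e:doubling} give
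\begin{equation}\label{e:slow}
\begin{gathered}
\int_{\bB_8}\big(|P_{\pi_r}^\perp p|^2+|P_T-P_{\pi_r}|^2\big)\le Ch^2,\qquad\int_{\bB_8}|p^\perp|^2\le CW,\\
\int_{\bB_8}\Big|p^\perp+\frac FHP^\perp_{\pi_r}p\Big|^2\le C(q+r^{\delta/2})h^2 .
\end{gathered}
\end{equation}
In particular $E_B\le Ch^2$ and $|P_{\pi_B}-P_{\pi_r}|\le Ch$. Write
\[
P_{\pi_r}^\perp p=p-P_{\pi_r}P_{\pi_B}p-P_{\pi_r}P_{\pi_B}^\perp p .
\]
The first two terms have the form $cp+\Lambda(P_{\pi_B}p)$, and the last has squared $L^2$ norm at most $Ch^4$. Since $F^2/H\le W$, we obtain, in the original units,
\begin{equation}\label{e:Pupper}
\varrho^{-2}\cP_B(z)\le CW+C\frac{h^2}{E_B}\big(q+r^{\delta/2}+W\big).
\end{equation}

\smallskip
\emph{Step 2: lower bound.} We claim that there is $c_0>0$ such that, for small $\varrho$, each $(m-1)$-dimensional subspace of $\R^{m+n}$ contains a unit vector $v$ with
\begin{equation}\label{e:Plower}
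\int_B|v^\perp|^2+h^{-2}\min_{c,\Lambda}\int_B\big|v^\perp-cp-\Lambda(P_{\pi_B}p)\big|^2\geq c_0 .
\end{equation}
Otherwise there are balls with $\varrho_k\to0$ and subspaces $V_k$ on whose unit spheres the left side tends to $0$. Along a subsequence $V_k\to V$, and the rescaled currents converge to a cone on which $v^\perp=0$ for all $v\in V$. This cone is a plane containing $V$. So $h_k\to0$ and Lemma \ref{l:flat} applies.

Use $g_B$-orthonormal coordinates in which $\pi_B$ is horizontal. Let $N_k$ be the Lipschitz approximation in $\bC_2$, with coincidence set $K_k$. By \eqref{e:bad} and Proposition \ref{p:super}, $\fb(B_2)=o(h_k^2)$. So $N_k/h_k$ is bounded in $W^{1,2}$, and we may assume that it converges in $L^2$ to some $u$. The plane $\pi_r$ is the graph of a linear map $h_kA_k$, and we may assume that $A_k\to A$.

On a sheet with slope $P$, the vertical component of $(v',v'')^\perp$ is $v''-Pv'+O(|v||P|^2)$. The squared $L^2$ norm of this error is $o(h_k^2)$. Hence the last estimate in \eqref{e:slow} gives
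\[
\int_{B_2}\big|DN_k\,x-(1+\alpha)N_k+\alpha h_kAx\big|^2=o(h_k^2).
\]
Taking average-free parts, we get the homogeneity hypothesis of Lemma \ref{l:wall} with exponent $1+\alpha$. Taking averages, we see that $\bar u-Ax$ is homogeneous of degree $1+\alpha\in[1,2[$.

Next apply \eqref{e:var} and \eqref{e:varerr} with $X=(0,\zeta(x))$. Since $|Dg_k|\le C\varrho_k=o(h_k)$, the function $\bar u$ is harmonic, and hence linear. If $|\mathring u|\equiv0$, the current would be within $o(h_k)$ of an $m$-dimensional subspace in $L^2(\bB_2)$. This would give $H(\varrho_k)\le o(h_k^2)+\varrho_k^{2\kappa}$, which is impossible: $H(\varrho_k)$ is comparable to $h_k^2$, and $H(\varrho)=\varrho^{2\alpha+o(1)}$ with $\alpha<\kappa$.

Finally, the vertical component of $cp+\Lambda(P_{\pi_B}p)$ on the $l$-th sheet is $cN_{k,l}$ plus a term independent of $l$. Thus for bounded $v_k=(v_k',v_k'')\in V_k$ we have
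\[
\min_c\int_{K_k\cap B_{1/8}}|D\mathring N_k\,v_k'-c\mathring N_k|^2=o(h_k^2).
\]
This contradicts Lemma \ref{l:wall} and proves the claim.

\smallskip
\emph{Step 3.} Since $E_B\le Ch^2$, \eqref{e:Plower} implies $\lambda_B\geq C^{-1}$. Applied to a subspace of $\pi_B$, it also gives $E_B(1+h^{-2})\geq C^{-1}$, so $h^2\le CE_B$. By \eqref{e:Pupper}, the series in Lemma \ref{l:criterion} converges at $z$.
\end{proof}

\section{The center manifold}\label{s:cm}

If $z$ is fast, then $H(r)\le Cr^{2-\delta}$. By Lemma \ref{l:flat} the oriented planes $\pi_r$ converge to a plane $\pi_z$ at the rate $r^{1-\delta/2}$. In the original coordinates we get, for small $r$,
\begin{equation}\label{e:fast}
\int_{\bB_r(z)}|\vec T-\vec\pi_z|^2d\|T\|\le C_zr^{m+2-\delta},\qquad\sup_{\spt T\cap\bB_r(z)}\dist(\cdot,z+\pi_z)\le C_zr^{1+\frac1{m+2}} .
\end{equation}
Let $A_j$ be the set of fast points at which \eqref{e:fast} holds with $C_z=j$ for all $r\le1/j$. Given $z_0\in A_j$, choose affine coordinates in which $z_0=0$, $g(0)=\Id$ and $\vec\pi_{z_0}=\vec e$. Dilate by a large factor and restrict $T$ to $\bC_2\cap\bB_3$. By Lindel\"of's theorem, the fast points are covered by countably many sets $A$ as in the following assumption, with $\eps$ as small as we wish.

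\begin{assumption}\label{a:cm}
We have $\|g-\Id\|_{C^1}\le\eps$ and $|Dg(p)-Dg(p')|\le\eps\varpi(|p-p'|)$. The current $T$ satisfies Assumption \ref{a:cyl} in $\bC_2$, with $\int\bt^2d\|T\|\le\eps$ and $|y|\le\eps$ on $\spt T$. The set $A$ lies in $\spt T\cap\bC_{1/8}$. Each $z\in A$ satisfies $|\vec\pi_z-\vec e\,|\le\eps$, and \eqref{e:fast} with $C_z=\eps$ for all $r>0$.
\end{assumption}

In this section $o(1)$ refers to $\eps\to0$. To \emph{subtract} a function $\varphi(x)$ means to transport $T$ and $g$ by the map $(x,y)\mapsto(x,y-\varphi(x))$. We fix
\[
\sigma:=\frac\delta{2m+6}.
\]

\begin{theorem}[Center manifold]\label{t:cm}
If $\eps$ is small, there are a function $\varphi\in C^{2,1-2\delta}$ and disjoint disks $B^i=B_{\ell_i}(x_i)$, with $\sup\ell_i=o(1)$, which have the following properties. The current $S$ obtained by subtracting $\varphi$ satisfies Assumption \ref{a:cyl} in $\bC_1$. Let $N$ be its Lipschitz approximation, and set
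\[
\su=|DN|^2+|N|^2,\qquad\fm=\fb+\big(|\bk|(|\bar N|+|D\bar N|)+|D\bar N|^2\big)\cL^m,\qquad\Gamma=B_{1/4}\setminus\bigcup_i5B^i .
\]
\begin{itemize}
\item[(i)] Over $\Gamma$, $\spt S\subset\{y=0\}$ and $\su=0$ a.e. Moreover $\fm(\Gamma)=0$.
\item[(ii)] Over $5B^i$, $|y|\le C\ell_i$ on $\spt S$ and $|N|\le C\ell_i$. Moreover
\[
\fm(5B^i)\le C\ell_i^{m+2+\delta},\qquad\ell_i^{m+2}\le C\int_{B^i}\su .
\]
\item[(iii)] $\ell_i^{1-2\sigma}\le|x_i-\p(z)|$ for every $z\in A$ and every $i$.
\end{itemize}
In particular, $A$ is contained in the graph of $\varphi$.
\end{theorem}

The proof rests on an equation for the barycenter $\bar S(x)=\frac1Q\langle S,\p,x\rangle(y)$.

\begin{lemma}\label{l:average}
Let Assumption \ref{a:cyl} hold in $\bC_s(x_0)$, with $s\le1$ and $|\bk-\bk(x_0)|\le Cs^{1-2\delta}$. Let $N$ be $1$-Lipschitz, with $|N|\le Cs$ and $\bG_N=S$ outside $U\times\R^n$. Assume that
\[
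(\|S\|+\|\bG_N\|)(U\times\R^n)+\int|DN|^2\le Cs^{m+2-2\delta}.
\]
Then both $v=\bar N$ and $v=\bar S$ solve in $B_s(x_0)$ an equation of the form
\begin{equation}\label{e:average}
a^{jk}(x_0)\partial_{jk}v=b(x_0)^{-1}\bk(x_0)+\dv\mu,
\end{equation}
where $\mu$ is a matrix valued measure of total variation at most $Cs^{m+2-2\delta}$.
\end{lemma}

\begin{proof}
Take $X=(0,\zeta(x))$ with $\zeta\in C^1_c(B_s(x_0))$ and $|D\zeta|\le1$, so that $|\zeta|\le s$. By \eqref{e:taylor}--\eqref{e:varerr},
\begin{multline*}
\Big|\int a^{jk}(x_0)\langle\partial_j\bar N,\partial_k\zeta\rangle_{b(x_0)}+\bk(x_0)\cdot\zeta\Big|\\
\le Cs^{m+2-2\delta}+C\int\big(|DN|^2+s|DN|+s\varpi(Cs)\big)\le Cs^{m+2-2\delta}.
\end{multline*}
The claim for $\bar N$ follows by duality. As in the proof of Lemma \ref{l:trunc}, $|D(\bar S-\bar N)|\le C\p_\sharp\|S-\bG_N\|$, which gives the claim for $\bar S$.
\end{proof}

Convolving $\mu$ with the gradient of the fundamental solution, we can write $v=v_0+v_1$. Here $v_0$ solves \eqref{e:average} with $\mu=0$, and
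\begin{equation}\label{e:v1}
\int_{B_s(x_0)}|v_1|\le Cs^{m+3-2\delta}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:cm}]
\emph{Step 1: stopping radii.} For $x\in B_1$ and $0<s\le1$ let
\[
E(x,s)=\min_\pi s^{-m}\int_{\bC_s(x)}|\vec T-\vec\pi|^2\,d\|T\|,
\]
and let $\pi_{x,s}$ be an optimal oriented plane. Let $\operatorname{osc}(x,s)$ be the diameter of the projection of $\spt T\cap\bC_s(x)$ to $\R^n$. Let $\ell(x)$ be the supremum of the radii $s$ for which one of the inequalities
\begin{equation}\label{e:go}
E(x,s)\le s^{2-2\delta},\qquad\operatorname{osc}(x,s)\le s
\end{equation}
fails, with $\ell(x)=0$ if there are none. Then $\sup\ell=o(1)$. Since $s^mE$ and $\operatorname{osc}$ are monotone in $s$, \eqref{e:go} holds for all positive $s\geq\ell(x)$, and one of the two is an equality at $s=\ell(x)$ if $\ell(x)>0$.

For $s\geq\ell(x)$ we have $|\vec\pi_{x,s}-\vec\pi_{x,2s}|\le Cs^{1-\delta}$ and $|\vec\pi_{x,s}-\vec e\,|^2\le C\eps s^{-m}$. Using the first bound at small scales and the second at large scales, we get $|\vec\pi_{x,s}-\vec e\,|=o(1)$ uniformly. Let $\varphi_{x,s}$ be an affine function whose graph is parallel to $\pi_{x,s}$ and meets $\spt T\cap\bC_s(x)$.

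By Vitali's lemma, choose disjoint disks $B^i=B_{\ell_i}(x_i)$, with $\ell_i=\ell(x_i)>0$, such that the disks $5B^i$ cover $\{\ell>0\}$. Let $\mathcal X=\{x_i\}_i\cup(B_1\setminus\bigcup5B^i)$. Distinct points $x,x'\in\mathcal X$ satisfy $|x-x'|\geq\max\{\ell(x),\ell(x')\}$.

To prove (iii), let $s=|x_i-\p(z)|+\ell_i$. By \eqref{e:fast}, $\spt T\cap\bC_{\ell_i}(x_i)\subset\bB_{2s}(z)$. According to which equality holds in \eqref{e:go}, either
\[
\ell_i^{m+2-2\delta}\le C\eps s^{m+2-\delta}\qquad\text{or}\qquad\ell_i\le C\eps\ell_i+C\eps s^{1+\frac1{m+2}} .
\]
In both cases $\ell_i^{1-2\sigma}\le o(1)s$, which gives (iii).

\smallskip
\emph{Step 2: construction of $\varphi$.} For $s\geq\ell(x)$, subtract $\varphi_{x,s}$ and take the Lipschitz approximation in $\bC_s(x)$. By \eqref{e:go} and \eqref{e:bad}, Lemma \ref{l:average} applies. So $\bar T=v_0+v_1$ on $B_s(x)$, where $v_1$ satisfies \eqref{e:v1} and $v_0$ solves an elliptic equation with constant coefficients and constant right side. Let
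\[
\Psi(s)=\min s^{-m}\int_{B_s(x)}|\bar T-\mathcal Q|,
\]
the minimum being taken over polynomials $\mathcal Q$ of degree at most $2$, and let $\mathcal Q_{x,s}$ be a minimizer. Interior estimates for the third derivatives of $v_0-\mathcal Q_{x,s}$ give
\[
\Psi(\theta s)\le C\theta^3\Psi(s)+C\theta^{-m}s^{3-2\delta}\qquad\text{for }0<\theta\le\tfrac12 .
\]
Fixing a small $\theta$ and iterating, we get $\Psi(s)\le Cs^{3-2\delta}$ for all $s\geq\ell(x)$.

Let $\mathcal Q_x=\mathcal Q_{x,\ell(x)}$, or $\mathcal Q_x=\lim_{s\to0}\mathcal Q_{x,s}$ if $\ell(x)=0$. Summing over dyadic scales gives $|D^j(\mathcal Q_x-\mathcal Q_{x,s})(x)|\le Cs^{3-2\delta-j}$ for $j\le2$ and $s\geq\ell(x)$. In particular the $\mathcal Q_x$ have bounded coefficients. For $x,x'\in\mathcal X$ we compare $\mathcal Q_{x,s}$ with $\mathcal Q_{x',s}$ at $s=2|x-x'|$, if this is at most $1$, and obtain
\[
|D^j(\mathcal Q_x-\mathcal Q_{x'})(x)|\le C|x-x'|^{3-2\delta-j},\qquad j\le2 .
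\]
Whitney's extension theorem \cite[Chapter VI]{Ste} provides $\varphi$ with $\|\varphi\|_{C^{2,1-2\delta}}\le C$ whose Taylor polynomial at each $x\in\mathcal X$ is $\mathcal Q_x$.

Let $x\in\mathcal X$ and $s\geq\ell(x)$. By the BV estimate of Lemma \ref{l:trunc} and the Poincar\'e inequality, $\bar T-\varphi_{x,s}$ has mean oscillation at most $Cs^{2-\delta}$ on $B_s(x)$. Hence $|D\varphi-D\varphi_{x,s}|\le Cs^{1-\delta}$ there. After subtracting $\varphi$ we thus have, for such $x$ and $s$,
\begin{equation}\label{e:S}
\int_{B_s(x)}|\bar S|\le Cs^{m+3-2\delta},\quad\int_{\bC_s(x)}\bt^2d\|S\|\le Cs^{m+2-2\delta},\quad|y|\le Cs\ \text{ on }\spt S\cap\bC_s(x).
\end{equation}
The last bound and $\sup\ell_i=o(1)$ give $\|\varphi\|_{C^0(B_1)}=o(1)$. By interpolation, $\|\varphi\|_{C^2(B_1)}=o(1)$. Therefore $S$ satisfies Assumption \ref{a:cyl} in $\bC_1$, $\nu(B_1)=o(1)$, and $\bk$ is bounded in $C^{0,1-2\delta}$. From now on we keep only the disks for which $5B^i$ meets $B_{1/4}$.

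\smallskip
\emph{Step 3: upper bounds.} By \eqref{e:S},
\[
\nu(B_s(x))\le\min\{Cs^{m+1-\delta},o(1)\}\le\lambda_0|B_s|
\]
if either $x\in\Gamma$ and $s>0$, or $x\in10B^i$ and $s\geq\ell_i$. So $\Gamma\subset K$, and (i) follows from \eqref{e:S}. Moreover, $U\cap10B^i$ is contained in the set $U$ associated with $S\res\bC_{11\ell_i}(x_i)$. Write $\ell=\ell_i$. By \eqref{e:bad} and Proposition \ref{p:super},
\begin{equation}\label{e:badi}
\fb(10B^i)\le C\ell^{m+(2-2\delta)(1+8\delta)}\le C\ell^{m+2+8\delta}.
\end{equation}
In particular $|K\cap10B^i|>0$, so $|N|\le C\ell$ on $10B^i$. It follows that $\int_{10B^i}|\bar N|\le C\ell^{m+3-2\delta}$.

We apply Lemma \ref{l:average} to $\bar N$ on $10B^i$. Testing \eqref{e:average} with a bump function gives $|\bk(x_i)|\le C\ell^{1-2\delta}$, and so $|\bk|\le C\ell^{1-2\delta}$ on $10B^i$. Write $\bar N=v_0+v_1$ as in \eqref{e:v1}. Interior estimates give $|Dv_0|\le C\ell^{2-2\delta}$ on $5B^i$. The weak type Calder\'on--Zygmund estimate, applied to mollifications of $\mu$, gives $|5B^i\cap\{|Dv_1|>t\}|\le C\ell^{m+2-2\delta}/t$. Since $|D\bar N|\le1$, integration in $t$ yields
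\[
\int_{5B^i}|D\bar N|\le C\ell^{m+2-2\delta}\log(1/\ell)\le C\ell^{m+2-3\delta}.
\]
Therefore $\int_{5B^i}|\bk|(|\bar N|+|D\bar N|)\le C\ell^{m+3-5\delta}$. Interpolating between $L^1$ and $L^3$ with \eqref{e:badi}, we also get $\int_{5B^i}|D\bar N|^2\le C\ell^{m+2+\delta}$. Since $\delta\le\frac18$, this proves the bound on $\fm(5B^i)$.

\smallskip
\emph{Step 4: lower bound.} Suppose that $E(x_i,\ell)=\ell^{2-2\delta}$. Comparing with the tangent plane to the graph of $\varphi$ at $x_i$ and using \eqref{e:badi}, we get $\ell^{m+2-2\delta}\le C\int_{B^i}|DN|^2+C\ell^{m+2}$. The last term can be absorbed.

Suppose instead that $\operatorname{osc}(x_i,\ell)=\ell$. Since $\Lip(\varphi)=o(1)$, some $p\in\spt S\cap\bC_\ell(x_i)$ has $|y|\geq\ell/4$. We have $\|S\|(\bB_{\ell/100}(p))\geq C^{-1}\ell^m$, so by \eqref{e:badi} the graph of $N$ meets this ball. As $\Lip(N)\le1$, it follows that $|N|\geq\ell/8$ on a fixed fraction of $B^i$.

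In both cases $\ell^{m+2}\le C\int_{B^i}\su$.
\end{proof}

\section{Finite order of contact}\label{s:carleman}

We keep the notation of Theorem \ref{t:cm}. Fix $z\in A$ and translate so that $\p(z)=0$.

\subsection{First variations}
As in \cite{GL}, set
\[
\rho=\big(a(0)^{-1}x\cdot x\big)^{1/2},\qquad\mu=a\nabla\rho\cdot\nabla\rho,\qquad Z=\mu^{-1}\rho\,a\nabla\rho,\qquad\Omega_R=\{\rho<R\}.
\]
Then $\mu$ is Lipschitz, $\mu=1+O(\rho)$, $Z\cdot\nabla\rho=\rho$ and $DZ=\Id+O(\rho)$. For a function $\psi$ of $\rho$ we write $\dot\psi=\rho\psi'$, so that $a\nabla\psi=\dot\psi\mu\rho^{-2}Z$. Define
\[
\se=a^{jk}\langle\partial_jN,\partial_kN\rangle_b,\quad\sg=\frac\mu{\rho^2}|DN\,Z|_b^2,\quad\sff=\frac\mu{\rho^2}\langle N,DN\,Z\rangle_b,\quad\sh=\frac\mu{\rho^2}|N|_b^2,
\]
and let $\fn=\fm+\rho^{-1}|N|\,\su\,\cL^m$. By Theorem \ref{t:cm},
\begin{equation}\label{e:small}
\ell_i\le C\ell_i^{2\sigma}\rho\ \text{ on }5B^i,\qquad|y|\le C\rho^{1+2\sigma}\ \text{ on }\spt S\cup\spt\bG_N\text{ near }x=0 .
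\end{equation}

Let $\psi,\phi,\chi$ be smooth functions of $x$ which depend only on $\rho$ and are supported near $0$. Inserting $X=(\psi Z,\phi\,y)$ in \eqref{e:var} and using \eqref{e:taylor}, \eqref{e:varerr} and \eqref{e:small}, we obtain
\begin{multline}\label{e:master}
\Big|\int\Big(\frac{\dot\psi}2+\frac{m-2}2\psi+\phi\Big)\se-\dot\psi\,\sg+\dot\phi\,\sff\Big|
\le C\int\rho|\psi|\se+C\int\big(|\psi|+|\dot\psi|+|\phi|+|\dot\phi|\big)\,d\fn\\
+C\int\big(\varpi(|N|)+|DN|\big)\,|\phi N-\psi\,DN\,Z| .
\end{multline}
Here the term with $\bk$ involves only $\bar N$ and $D\bar N$, and is therefore bounded by the integral with respect to $\fn$. Next, $Z\cdot\nabla\sh=2\sff-2\sh+O(\rho)\sh$. So the identity $\int\dv(\chi\sh Z)=0$ gives
\begin{equation}\label{e:div}
\Big|\int\big(\dot\chi+(m-2)\chi\big)\sh+2\chi\sff\Big|\le C\int\rho|\chi|\sh .
\end{equation}

\begin{lemma}\label{l:sum}
Let $R$ be small. Suppose that $\ell_i\le\bar\ell$ and $\sup_{5B^i}w\le C\inf_{5B^i}w$ whenever $5B^i$ meets $\Omega_R$, where $w\geq0$. Then these disks lie in $\Omega_{R'}$, with $R'=(1+C\bar\ell^{2\sigma})R$, and
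\[
\int_{\Omega_R}w\,d\fn\le C\bar\ell^\sigma\int_{\Omega_{R'}}w\rho^\sigma\su .
\]
\end{lemma}

\begin{proof}
The inclusion follows from \eqref{e:small}. On $5B^i$ we have $\ell_i^\delta+\rho^{-1}|N|\le C\ell_i^{2\sigma}\le C\bar\ell^\sigma\rho^\sigma$. This bounds the second summand of $\fn$ pointwise. By Theorem \ref{t:cm}(ii) it also gives $\int_{5B^i}w\,d\fm\le C\bar\ell^\sigma\int_{B^i}w\rho^\sigma\su$, and the disks $B^i$ are disjoint.
\end{proof}

\subsection{The Carleman estimate}
Set
\[
\cU(R)=\int_{\Omega_R}\su+\sum_{5B^i\cap\Omega_R\neq\emptyset}\ell_i^{m+2}.
\]

\begin{proposition}\label{p:ucp}
If $\cU(R)=O(R^K)$ for every $K$, then $z$ is a regular point.
\end{proposition}

\begin{proof}
If $\cU(R)=0$ for some $R>0$, then $\Omega_R\subset\Gamma$, and $\spt T$ is the graph of $\varphi$ near $z$. So assume that $\cU>0$. Let $R$ be small and set
\[
\tau=\cU(R)^{-\frac\sigma{3m+6}},\qquad\theta=\tau^{-1/2}.
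\]
Then $\tau\geq1/R$, and $\ell_i^\sigma\le\tau^{-3}$ whenever $5B^i$ meets $\Omega_R$. We claim that
\begin{equation}\label{e:halving}
\cU\big((1-4\theta)R\big)\le\tfrac12\,\cU(R).
\end{equation}
When \eqref{e:halving} is iterated, the numbers $\theta$ decrease geometrically. So the radii converge to some $R_\infty>0$ with $\cU(R_\infty)=0$, a contradiction. It remains to prove \eqref{e:halving}.

\smallskip
\emph{Step 1: the weight.} Set
\[
\lambda=\tau(2-\rho^\sigma),\qquad\hat\lambda=\lambda+\tfrac{m-2}2,\qquad\eta=\tfrac\sigma8\rho^\sigma .
\]
Let $w$ solve $\dot w=-2\hat\lambda w$, with $w=1$ at $\rho=(1-2\theta)R$. Note that $w\le\rho^{-5\tau}$. Let $\zeta(\rho)$ be a cutoff which equals $1$ on $\Omega:=\Omega_{(1-2\theta)R}$ and is supported in $\Omega_{(1-\theta)R}$, with $|\dot\zeta|\le C/\theta$.

We use \eqref{e:master} with $\psi=\zeta w$ and $\phi=(\lambda+\eta)\psi$. Since $\cU$ vanishes to infinite order, all the integrals converge, and the singularity of $w$ at the origin is removed by a cutoff and a limit. On $\Omega_R\setminus\Omega$ we have $w\le1$. So the part of the left side coming from this annulus is at most $\tau^C\cU(R)$.

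Put $\sq=\sg-2\lambda\sff+\lambda^2\sh=\mu\rho^{-2}|DN\,Z-\lambda N|_b^2$. In $\Omega$ the integrand on the left of \eqref{e:master} is
\[
w\big(\eta\,\se+2\hat\lambda\,\sq+\Xi\,\sff-2\hat\lambda\lambda^2\sh\big),\qquad\Xi:=2\hat\lambda(\lambda-\eta)+\dot\lambda+\dot\eta .
\]
By \eqref{e:div} with $\chi=\Xi\psi$, we may replace $\Xi\,\sff$ with $(\lambda\Xi-\frac12\dot\Xi+O(\tau^2\rho))\sh$, at the cost of another $\tau^C\cU(R)$. Since $\frac12\dot\Xi=2\lambda\dot\lambda+O(\tau\rho^\sigma)$, the total coefficient of $w\sh$ becomes
\[
-\lambda\dot\lambda-2\lambda^2\eta+O(\tau\rho^\sigma+\tau^2\rho)\geq\tfrac\sigma4\tau^2\rho^\sigma .
\]
Hence the left side of \eqref{e:master} is at least $C^{-1}\mathcal J-\tau^C\cU(R)$, where
\[
\mathcal J:=\int_\Omega w\big(\rho^\sigma\se+\tau^2\rho^\sigma\sh+\tau\sq\big).
\]

\smallskip
\emph{Step 2: the errors.} We show that each term on the right of \eqref{e:master} is at most $\gamma\mathcal J+\tau^C\cU(R)$, for any given $\gamma>0$, once $R$ is small. For the first term this is clear.

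The second is at most $C\tau^2\int_{\Omega_{(1-\theta)R}}w\,d\fn$. By \eqref{e:small}, the oscillation of $\log w$ on $5B^i$ is at most $C\tau\ell_i^{2\sigma}\le1$. So Lemma \ref{l:sum} bounds this term by $C\tau^{-1}\int_{\Omega_R}w\rho^\sigma\su$, which is enough.

For the third term, note that $|\phi N-\psi DN\,Z|\le C\psi\rho(\sq+\rho^\sigma\sh)^{1/2}$. By Young's inequality it suffices to estimate
\[
C_\gamma\tau^{-1}\int\psi\rho^2\big(|DN|^2+\varpi(|N|)^2\big).
\]
The part with $|DN|^2$ is harmless. By \eqref{e:mod} with $s=\rho^{4\tau}$,
\begin{equation}\label{e:threehalves}
\tau^{-1}\rho^2\varpi(|N|)^2\le C\tau^2\rho^2\log^3(1/\rho)\big(\rho^2\sh+\rho^{8\tau}\big)\le o(1)\,\tau^2\rho^\sigma\sh+C\tau^2\rho^{8\tau}.
\end{equation}
Finally $\int\psi\rho^{8\tau}\le2^{-\tau}\le\cU(R)$. Inequality \eqref{e:threehalves} is the only place where a larger exponent than $3/2$ would not do.

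\smallskip
\emph{Step 3.} We have shown that $\int_\Omega w\rho^\sigma\su\le C\mathcal J\le\tau^C\cU(R)$. On $\Omega_{(1-3\theta)R}$ we have $w\rho^\sigma\geq e^{\tau\theta}(R/2)^\sigma$. The disks $5B^i$ which meet $\Omega_{(1-4\theta)R}$ lie in $\Omega_{(1-3\theta)R}$. So, by Theorem \ref{t:cm}(ii),
\[
\cU\big((1-4\theta)R\big)\le C\int_{\Omega_{(1-3\theta)R}}\su\le\tau^Ce^{-\sqrt\tau}\,\cU(R).
\]
This proves \eqref{e:halving}.
\end{proof}

\section{Frequency function and fast points}\label{s:fast}

Let $z\in A\cap\sing(T)$, with $\p(z)=0$. By Proposition \ref{p:ucp} there is $K\geq2$ such that $\cU(r)\geq r^K$ along a sequence $r\downarrow0$. Fix a cutoff $\zeta(\rho)$ with small support which equals $1$ near the origin, and let $\Phi=\zeta e^{-\rho^2/2r^2}$. We reuse the letters of Section \ref{s:planar}:
\begin{align*}
H&=r^{-m}\int\rho^2\Phi\,\sh+r^{2K},&F&=r^{-m}\int\rho^2\Phi\,\sff+Kr^{2K},\\
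W&=r^{-m}\int\rho^2\Phi\,\sg+K^2r^{2K},&D&=r^{2-m}\int\Phi\,\se+Kr^{2K}.
\end{align*}
With $I=D/H$ and $q=W/H-F^2/H^2$ we have, as in \eqref{e:q},
\begin{equation}\label{e:q2}
qH\geq r^{-m}\int\Phi\mu\Big|DN\,Z-\frac FHN\Big|_b^2 .
\end{equation}

\begin{proposition}\label{p:freq}
There is $\alpha\in\,]1,K[$ such that $I$, $F/H$ and $rH'/(2H)$ tend to $\alpha$ as $r\downarrow0$. Moreover $\int_0^{r_0}q\,\frac{dr}r<\infty$ for some $r_0>0$.
\end{proposition}

\begin{proof}
Apply \eqref{e:master} with $(\psi,\phi)=(\Phi,0)$ and with $(\psi,\phi)=(0,\Phi)$, and \eqref{e:div} with $\chi=\rho^2\Phi/r^2$. We claim that this gives
\begin{equation}\label{e:ode2}
|rD'-2W|+|D-F|+|rH'-2F|\le Cr^\sigma(H+D).
\end{equation}
Let $R=r^{1-\sigma/4}$. All contributions from outside $\Omega_R$ are smaller than any power of $r$, whereas $H\geq r^{2K}$. In $\Omega_R$ we have $\dot\Phi=-\rho^2\Phi/r^2$, which identifies the main terms after multiplication by $r^{2-m}$.

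It remains to bound the errors in $\Omega_R$. There $|\dot\Phi|\le r^{-\sigma/2}\Phi$, and the oscillation of $\log\Phi$ on $5B^i$ is at most $Cr^{-\sigma/2}R^{2\sigma}\le1$. By Lemma \ref{l:sum} with $\bar\ell=CR$, the terms with $\fn$ contribute at most $Cr^{-\sigma/2}R^{2\sigma}(H+D)$. By \eqref{e:mod} with $s=r^K$, the other errors contribute at most $CR\log^{3/2}(1/r)(H+D)$. This proves \eqref{e:ode2}.

As in \eqref{e:I'}, it follows that
\[
rI'=2q+O\big(r^\sigma(1+I)^2\big),\qquad\Big|\frac{rH'}{2H}-I\Big|+\Big|\frac FH-I\Big|\le Cr^\sigma(1+I).
\]
Thus $\frac I{1+I}+Cr^\sigma$ is nondecreasing, and $I$ has a limit $\alpha\in[0,\infty]$. The limit is finite because $H\geq r^{2K}$. The other two limits and the integrability of $q$ follow, and $H=r^{2\alpha+o(1)}$. Since $\cU(r)\le C\int_{\Omega_{2r}}\su\le CH(r)$, we have $2\alpha\le K$. By \eqref{e:small}, $H\le Cr^{2+4\sigma}$, so $\alpha>1$.
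\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:slow} and Theorem \ref{t:cm}, it suffices to show that $\p(A\cap\sing(T))$ is countably $(m-2)$-rectifiable. We apply Lemma \ref{l:criterion} in $\R^m$ with
\[
\cP_B(x_0)=\min_{c\in\R}\int_B\big|DN(x)\,(x-x_0)-cN(x)\big|^2dx
\]
for $B\subset B_1$, and $\cP_B=0$ otherwise. Fix $z$ as above. For each small dyadic $\varrho$ choose $r\in[\varrho,2\varrho]$ in such a way that $\sum_\varrho q(r)<\infty$. Let $B\in\mathscr B(\p(z))$ have radius $\varrho$. Since $Z=x+O(\rho^2)$, \eqref{e:q2} gives
\[
\cP_B(\p(z))\le Cr^m\big(q(r)+r^2\big)H(r).
\]
So it is enough to prove that $\lambda_B\geq C^{-1}r^{m-2}H(r)$ for small $\varrho$.

Suppose that this fails along a sequence $r_k\to0$. Rescale $S$, $g$ and $N$ by $r_k$, so that $N_k(x)=N(r_kx)/r_k$, and set $h_k^2=H(r_k)/r_k^2$. Then $r_k^K\le h_k\to0$. We check the hypotheses of Lemma \ref{l:wall} on a large fixed ball $B_R$.

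Since $I$ is bounded, $N_k/h_k$ is bounded in $W^{1,2}(B_R)$, and we may assume that it converges in $L^2$ to some $u$. We have $r^{2K}=o(H(r))$ and $H(2r)\le CH(r)$. The latter bounds the contribution of $\{|x|>Rr\}$ to $H(r)$ by $Ce^{-R^2/C}H(r)$. Hence $|u|\not\equiv0$ if $R$ is large. By \eqref{e:q2} and $q(r_k)\to0$,
\[
\int_{B_R}|DN_k\,x-\alpha N_k|^2=o(h_k^2).
\]
By Lemma \ref{l:sum} with $w=1$, on $B_R$ we also have
\[
\M(S_k-\bG_{N_k})+\int\big(|DN_k|^3+|D\bar N_k|^2\big)=o(h_k^2).
\]
So $\bar u$ is constant and $\alpha$-homogeneous. Hence $\bar u=0$ and $|\mathring u|\not\equiv0$.

The rescaled ball $B$ contains $B_{1/4}$. The failure of the bound on $\lambda_B$ thus provides $(m-1)$-dimensional subspaces $V_k\to V$ such that $\min_c\int_{B_{1/4}}|D\mathring N_k\,v-c\mathring N_k|^2=o(h_k^2)$, uniformly for unit vectors $v\in V_k$. This contradicts Lemma \ref{l:wall}.
\end{proof}

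\section{Optimality}\label{s:examples}

In this section we prove Theorem \ref{t:sharp}. The examples are calibrated, so their products with Euclidean factors cover all larger dimensions and codimensions. The assertion on submanifolds follows from the first one by K\"all\'en's theorem \cite{Kal}: a compact manifold with a $C^{1,\theta}$ metric embeds isometrically in a Euclidean space with regularity $C^{1,\alpha}$, for any $\alpha<\frac{1+\theta}2$. Indeed, our metrics are $C^{1,\theta}$ for all $\theta<1$ and can be extended from a small ball to a torus. We take as $\Sigma$ the image of the ball.

\subsection{The case $\beta>2$}
We use branching geodesics, cf.\ \cite{Har}. Near the origin of $\R^2$ let $f(y)=y^2\log^\beta(1/|y|)$ and $g=(1+f(y))(dt^2+dy^2)$. The closed form $dt+\sqrt{f(y)}\,dy$ has norm one and calibrates the graphs of the solutions of $y'=\sqrt{f(y)}$. Since $\beta>2$, besides $y\equiv0$ there is a solution which vanishes exactly for $t\le0$. The sum of these two graphs is minimizing and has one singular point.

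\subsection{The case $\beta>3/2$}
We work near the origin of $\C\times\C^2$, with coordinates $(z,y)$ and $z=t+is$. Write $\beta=\frac32+\frac2d$ with $d>0$. For small $t>0$ set
\[
h=t^{-d},\qquad k=-h',\qquad L=t^{1+d/2},\qquad V=k/L=d\,h^\beta .
\]
Note that $t^{-1}\le L^{-1}\le k$, and so $t^{-2}\le L^{-2}\le V$.

\smallskip
\emph{Step 1: the current.} Choose $\chi\in C_c^\infty(]-1,1[)$ with $\sum_j\chi(\cdot-j)^2=1$. Let $k_j$ be the value of $k$ where $h=j^2$, and let $\mathbf e_j$ alternate between the two standard basis vectors of $\C^2$. Define $w=0$ for $t\le0$, and
\[
w=e^{-h}\sum_j\chi(\sqrt h-j)\,e^{ik_js}\,\mathbf e_j\qquad\text{for }t>0 .
\]
On the support of the $j$-th term, $|k-k_j|\le CL|k'|\le C/L$. Since $2\bar\partial=\partial_t+i\partial_s$, we get for $t>0$
\[
|w|=e^{-h},\qquad|D^lw|\le C_lk^le^{-h},\qquad|D^l\bar\partial w|\le C_lL^{-1}k^le^{-h}.
\]
In particular $w$ is smooth. Let $T$ be the sum of the graphs of $0$ and of $w$. Its singular set is the line $\{t=0,\ y=0\}$.

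\smallskip
\emph{Step 2: a calibration near the graphs.} In this step $t>0$ and $|y|\le e^{-h/5}$. Put $f=2\overline{\bar\partial w}$, where the long bar and the bar in $\bar w$ denote complex conjugation. The complex symmetric matrix
\[
M=\frac{f\bar w^T+\bar wf^T}{|w|^2}-\frac{(f^Tw)\,\bar w\bar w^T}{|w|^4}
\]
satisfies $Mw=f$ and $|D^lM|\le C_lL^{-1}k^l$. Let $\mathcal W=\frac12y^TMy$ and $\lambda=\frac12\langle iy,dy\rangle+\operatorname{Im}(\mathcal W\,dz)$. With $\Omega_y$ the K\"ahler form of $\C^2$, set
\[
\Omega:=dt\wedge ds+d\lambda=(1+u)\,dt\wedge ds+\Omega_y+\operatorname{Im}(\vartheta^Tdy\wedge dz),
\]
where $\vartheta=My$ and $u=2\operatorname{Re}\bar\partial\mathcal W$. We have $|\vartheta|\le C|y|/L$, $|D\vartheta|\le C/L$ and $|D^2\vartheta|\le CV$. Also $|D^lu|\le CV|y|^{2-l}$ for $l\le2$.

Write $\Omega=\langle\mathcal A\,\cdot,\cdot\rangle$. The metric $g_1=(\mathcal A^T\mathcal A)^{1/2}$ is compatible with $\Omega$. By Wirtinger's inequality, $\Omega$ calibrates for $g_1$ the complex lines of $J=g_1^{-1}\mathcal A$. The part of $\mathcal A$ which is linear in $\vartheta$ anticommutes with $i$. So $g_1-\Id$ is a smooth function of $(\vartheta,u)$ of size $O(|\vartheta|^2+|u|)$, and
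\begin{equation}\label{e:g1}
|D^l(g_1-\Id)|\le CV|y|^{2-l},\qquad l\le2 .
\end{equation}
The plane $\{y=0\}$ is $J$-complex.

The $J$-complex line through a vector $(1,v)$, with $v$ small, contains a unique vector $(i,\Upsilon(\vartheta,u,v))$. The function $\Upsilon$ is smooth and odd in $(\vartheta,v)$, and its linear part at the origin is $iv-i\bar\vartheta$. On the graph of $w$ we have $\partial_sw=i\partial_tw-i\bar\vartheta$. Hence the defect $\partial_sw-\Upsilon(\vartheta,u,\partial_tw)$ is $O(k^Ce^{-3h})$ there, together with its first two derivatives.

The symplectic group acts transitively on symplectic planes. So the implicit function theorem gives symmetric matrices $\mathcal S(z)$, with the same bounds as the defect, such that $\exp(\mathcal A^{-1}\mathcal S)$ maps the tangent plane of the graph at $(z,w(z))$ to a $J$-complex line. Let $\chi_0$ be a cutoff which equals $1$ near $0$ and is supported in $[-\frac12,\frac12]$. Define
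\[
\Psi=\exp\big(\chi_0(e^h|y-w|)\,\mathcal A^{-1}\mathcal S\big),\qquad g_2=g_1(\Psi\,\cdot,\Psi\,\cdot).
\]
Each matrix $\Psi$ preserves $\Omega$. Thus $\Omega$ has comass one for $g_2$ and calibrates both graphs. Moreover $g_2=g_1$ for $|y|\geq2e^{-h}$, and
\begin{equation}\label{e:g2}
|D^l(g_2-g_1)|\le Ck^Ce^{-(3-l)h},\qquad l\le2 .
\end{equation}

\smallskip
\emph{Step 3: cutting off.} Let $\zeta$ be smooth and nondecreasing, equal to $0$ on $]-\infty,0]$ and to $1$ on $[1,\infty[$. Since $1-\zeta$ is nonnegative and has bounded second derivative, $\zeta'^2\le C(1-\zeta)$. Let $\zeta_j=\zeta(5h^{-1}\log(1/|y|)-j)$ for $t>0$, and $\zeta_j=0$ for $t\le0$. With a large constant $C_*$, set
\[
\phi=dt\wedge ds+d(\zeta_2\lambda),\qquad g=\Id+\zeta_3(g_2-\Id)+(1-\zeta_3)\zeta_1C_*V|y|^2\,\Id .
\]
We claim that $\phi$ has comass at most one for $g$. Where $\zeta_2=0$, we have $\phi=dt\wedge ds$ and $g\geq\Id$. Where $\zeta_2=1$, we have $\phi=\Omega$, and $g\geq g_2$ by \eqref{e:g1}.

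In the remaining region $g=(1+C_*V|y|^2)\Id$. With $\eta=\frac12(1-\zeta_2)$ we can write
\[
\phi=\Big[(1-\eta)\,dt\wedge ds+\Omega'+\zeta_2\operatorname{Im}(\vartheta^Tdy\wedge dz)\Big]+\Big[\eta\,dt\wedge ds+\Omega''\Big]+u'\,dt\wedge ds,
\]
where $|u'|\le CV|y|^2$ and
\[
\Omega'=\zeta_2\Omega_y+\tfrac12d_y\zeta_2\wedge\langle iy,dy\rangle,\qquad\Omega''=\tfrac12\partial_t\zeta_2\,dt\wedge\langle iy,dy\rangle+d_y\zeta_2\wedge\operatorname{Im}(\mathcal W\,dz).
\]
The Euclidean comass of a $2$-form is the top eigenvalue of the Hermitian matrix obtained by multiplying its matrix by $i$.

The form $\Omega'$ has type $(1,1)$. Its eigenvalues are $\zeta_2$ and $\zeta_2-\frac{5\zeta'}{2h}$, and both lie in $[-\frac14,1-\eta]$. So, in the decomposition by types, the Hermitian matrix of the first bracket has diagonal blocks bounded above by $1-\eta\geq\frac12$ and by $\frac14$, and off-diagonal blocks of size $O(|\vartheta|)$. Its comass is therefore at most $1-\eta+C|\vartheta|^2$.

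The form $\Omega''$ pairs $\C$ with $\C^2$, and $|\Omega''|^2\le C\zeta'^2V|y|^2\le C\eta V|y|^2$. So the second bracket has comass at most $\eta+C|\Omega''|^2/\eta$. In total, $\phi$ has Euclidean comass at most $1+CV|y|^2$, and the claim follows for large $C_*$.

The form $\zeta_2\lambda$ is Lipschitz, and it is smooth outside the line $\{t=0,\ y=0\}$, which is $\cH^2$-null. By mollification and dominated convergence, $\phi$ vanishes on compactly supported integral cycles. It calibrates $T$ almost everywhere. Hence $T$ is $g$-minimizing.

\smallskip
\emph{Step 4: regularity of $g$.} The tensor $g-\Id$ vanishes unless $t>0$ and $|y|\le e^{-h/5}$. By \eqref{e:g1} and \eqref{e:g2},
\[
|g-\Id|+|Dg|\le Ce^{-h/10},\qquad|D^2g|\le Ch^\beta\qquad\text{for }t>0 .
\]
Consider a segment of small length $r$. On the part where $t\le0$ or $h\geq10\log(1/r)$, we have $|Dg|\le Cr$. The rest is a subsegment, on which $|D^2g|\le C\log^\beta(1/r)$. So $Dg$ oscillates by at most $C\varpi_\beta(r)$ on the segment. This completes the proof of Theorem \ref{t:sharp}. \qed

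\appendix

\section{Coordinates on $C^{1,1}$ submanifolds}

The following lemma is a variant of the regularity theory in harmonic coordinates of \cite{DK,JK}.

\begin{lemma}\label{l:harmonic}
Near each of its points, a $C^{1,1}$ submanifold has a $C^1$ chart in which the induced metric is $C^1$ and satisfies $|Dg(p)-Dg(p')|\le C\varpi_1(|p-p'|)$.
\end{lemma}

\begin{proof}
Let $d$ be the dimension. After a dilation, the submanifold is locally the graph over $\bB_2\subset\R^d$ of a map with small $C^{1,1}$ norm. Mollify this map. The induced metrics are smooth and uniformly close to $\Id$ in $C^1$, and by the Gauss equations their curvatures are uniformly bounded.

For each of these metrics, take the harmonic functions on $\bB_1$ whose boundary values are the coordinates. By the $W^{2,4d}$ estimates they form a chart which is close to the identity in $C^{1,3/4}$. In this chart the metric is uniformly bounded in $W^{1,4d}$, and
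\[
g^{ab}\partial_{ab}g_{jk}=-2\operatorname{Ric}_{jk}+O(|Dg|^2).
\]
Interior estimates bound $g$ in $W^{2,2d}\subset C^{1,1/2}$ on a smaller ball. So the right side is bounded there.

Fix $p$ and put $f=g^{ab}(p)\partial_{ab}g_{jk}$. Then $|f|\le C+C|\cdot-p|\,|D^2g|$, so the $L^{2d}$ means of $f$ on the balls $\bB_r(p)$ are uniformly bounded. Up to a solution of the homogeneous equation, $g_{jk}$ is the Newtonian potential of $f$ for the operator $g^{ab}(p)\partial_{ab}$. The ball $\bB_{2|p-p'|}(p)$ and each larger dyadic annulus around $p$ contribute at most $C|p-p'|$ to $|Dg(p)-Dg(p')|$. This gives the estimate, uniformly in the mollification parameter. A subsequence of the charts and of the metrics converges in $C^1$, and the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alm} F.~J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.

\bibitem{AT} J. Azzam and X. Tolsa, \emph{Characterization of $n$-rectifiability in terms of Jones' square function: Part II}, Geom. Funct. Anal. 25 (2015).

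\bibitem{CSS} L. Caffarelli, S. Salsa and L. Silvestre, \emph{Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian}, Invent. Math. 171 (2008).

\bibitem{CS} G. Caldini and A. Skorobogatova, \emph{Hausdorff measure bounds for density-$Q$ flat singularities of minimizing integral currents}, arXiv:2504.19234.

\bibitem{DF} C. De Lellis and I. Fleschler, \emph{An elementary rectifiability lemma and some applications}, arXiv:2307.02866.

\bibitem{DMSV} C. De Lellis, A. Marchese, E. Spadaro and D. Valtorta, \emph{Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps}, arXiv:1612.01813.

\bibitem{DMS} C. De Lellis, P. Minter and A. Skorobogatova, \emph{The fine structure of the singular set of area-minimizing integral currents III}, arXiv:2304.11553.

\bibitem{DSk} C. De Lellis and A. Skorobogatova, \emph{The fine structure of the singular set of area-minimizing integral currents I, II}, arXiv:2304.11552, arXiv:2304.11555.

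\bibitem{DS1} C. De Lellis and E. Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. 211 (2011).

\bibitem{DS2} C. De Lellis and E. Spadaro, \emph{Multiple valued functions and integral currents}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 14 (2015).

\bibitem{DS3} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents I: gradient $L^p$ estimates}, Geom. Funct. Anal. 24 (2014).

\bibitem{DS4} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents II: center manifold}, Ann. of Math. 183 (2016).

\bibitem{DS5} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents III: blow-up}, Ann. of Math. 183 (2016).

\bibitem{DK} D. DeTurck and J. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).

\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES 132 (2020).

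\bibitem{GL} N. Garofalo and F.-H. Lin, \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J. 35 (1986).

\bibitem{HS} A. Halavati and L. Spolaor, \emph{Carleman estimates for stationary $Q$-valued maps: a variational approach}, arXiv:2508.14388.

\bibitem{Har} P. Hartman, \emph{On the local uniqueness of geodesics}, Amer. J. Math. 72 (1950).

\bibitem{JS} R. Jerrard and H.~M. Soner, \emph{Functions of bounded higher variation}, Indiana Univ. Math. J. 51 (2002).

\bibitem{JK} J. Jost and H. Karcher, \emph{Geometrische Methoden zur Gewinnung von a-priori-Schranken f\"ur harmonische Abbildungen}, Manuscripta Math. 40 (1982).

\bibitem{Kal} A. K\"all\'en, \emph{Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. 16 (1978).

\bibitem{KW} B. Krummel and N. Wickramasekera, \emph{Analysis of singularities of area-minimizing currents}, Parts I and II, preprints (2023); Part III, arXiv:2607.13356; Part IV, arXiv:2611.40208.

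\bibitem{Lew} J.~L. Lewis, \emph{On very weak solutions of certain elliptic systems}, Comm. Partial Differential Equations 18 (1993).

\bibitem{Mes} V.~Z. Meshkov, \emph{On the possible rate of decay at infinity of solutions of second order partial differential equations}, Math. USSR-Sb. 72 (1992).

\bibitem{NV} A. Naber and D. Valtorta, \emph{The singular structure and regularity of stationary varifolds}, J. Eur. Math. Soc. 22 (2020).

\bibitem{NR} S. Nardulli and R. Resende, \emph{Interior regularity of area minimizing currents within a $C^{2,\alpha}$-submanifold}, arXiv:2404.17407.

\bibitem{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{SW} L. Simon and N. Wickramasekera, \emph{A frequency function and singular set bounds for branched minimal immersions}, Comm. Pure Appl. Math. 69 (2016).

\bibitem{Ste} E.~M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

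\end{thebibliography}

\end{document}
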